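\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof.}}{\hspace*{\fill}$\blacksquare$\vspace{1ex}}
\newenvironment{proofof}[1]{\vspace{1ex}\noindent{\bf Proof of #1.}}{\hspace*{\fill}$\blacksquare$\vspace{1ex}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Haa}{\mathbb H}
\newcommand{\eR}{\mathbb R}
\newcommand{\Pee}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Zb}{Z_{\mathrm b}}
\newcommand{\Zw}{Z_{\mathrm w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cross}{cross}
\DeclareMathOperator{\two}{two}
\DeclareMathOperator{\Var}{Var}

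\begin{document}

\title{The critical probability for Voronoi percolation\\ in hyperbolic space is analytic in the intensity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study percolation on the Poisson-Voronoi tessellation of hyperbolic space of dimension $d\geq2$, and prove that the critical probability is a real-analytic function of the intensity on all of $(0,\infty)$. In the hyperbolic plane we also prove that the decay rate of the connection probability and the Hausdorff dimension of the limit set are analytic throughout the non-uniqueness phase.
\end{abstract}

\section{Introduction and statement of results}

Take a Poisson point process of constant intensity $\lambda$ on the hyperbolic space $\Haa^d$, where $d\geq2$. Give each of its Voronoi cells an independent colour, black with probability $p$ and white otherwise. A \emph{cluster} is a connected component of the union of the black cells, and the \emph{critical probability} is
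$$p_c(\lambda):=\inf\{p:\Pee_{\lambda,p}(\text{some cluster is unbounded})>0\}.$$
Precise definitions are given in Section~\ref{sec:prelim}. In Euclidean space the intensity can be scaled away. In $\Haa^d$ it cannot, and $\lambda\mapsto p_c(\lambda)$ is a curve in the phase diagram.

For $d=2$, Benjamini and Schramm~\cite{BS} proved that $p_c$ is continuous, takes values in $(0,1/2)$ and tends to zero with $\lambda$. They also showed that there are infinitely many unbounded clusters when $p_c<p<p_u:=1-p_c$, and exactly one when $p\geq p_u$. Hansen and M\"uller proved that $p_c(\lambda)\to1/2$ as $\lambda\to\infty$~\cite{HM1} and that $p_c(\lambda)\sim\pi\lambda/3$ as $\lambda\to0$~\cite{HM2}. For every $d$, B\"uhler, Dembin, Radhakrishnan and Severo~\cite{BDRS} proved that $0<p_c(\lambda)<1$ and that $p_c(\lambda)$ tends to the Euclidean critical probability as $\lambda\to\infty$.

These asymptotic results describe the ends of the curve. In between there is neither a small parameter nor a formula, and to our knowledge $p_c$ was not known to be continuously differentiable on any interval. Our main result covers the whole curve.

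\begin{theorem}\label{thm:main}
For every $d\geq2$, the function $\lambda\mapsto p_c(\lambda)$ is real-analytic on $(0,\infty)$.
\end{theorem}

\begin{corollary}\label{cor:finite}
Let $d=2$. Then $p_u$ is real-analytic, the zeros of $p_c'$ are isolated, and for each $p\in(0,1/2)$ the equation $p_c(\lambda)=p$ has finitely many solutions.
\end{corollary}

In particular, the critical curve of the plane is piecewise strictly monotone. We do not settle the question, going back to~\cite{BS}, of whether it is increasing everywhere. Nor do we treat the uniqueness threshold for $d\geq3$, on which see~\cite{BDRS,IM}.

Let $\tau_{\lambda,p}(r)$ be the probability that two given points at distance $r$ lie in the same cluster, and put
$$\Delta(\lambda,p):=-\lim_{r\to\infty}\frac1r\log\tau_{\lambda,p}(r).$$
The limit exists by Lemma~\ref{lem:rate}. Theorem~\ref{thm:main} comes from the fact that $\Delta$ has no singularity on the critical curve. In the plane it has none below $p_u$.

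\begin{theorem}\label{thm:rate}
Suppose that $d\geq2$ and $0<p_0\leq p_c(\lambda_0)$, or that $d=2$ and $0<p_0<p_u(\lambda_0)$. Then, on a neighbourhood of $(\lambda_0,p_0)$, the function $\Delta$ is real-analytic, $\partial_p\Delta<0$, and
$$\tau_{\lambda,p}(r)=A(\lambda,p)\,e^{-\Delta(\lambda,p)r}\,\big(1+O(e^{-cr})\big),$$
where $A$ is positive and real-analytic and $c>0$. Moreover, $\Delta(\lambda,p_c(\lambda))=d-1$ for all $\lambda$.
\end{theorem}

The \emph{limit set} is the set of points of the ideal boundary at which some single cluster accumulates.

\begin{corollary}\label{cor:dim}
Let $d=2$ and $p_c(\lambda)<p<p_u(\lambda)$. The limit set almost surely has Hausdorff dimension $1-\Delta(\lambda,p)$. This dimension is real-analytic in $(\lambda,p)$, and for fixed $\lambda$ it is a diffeomorphism from $(p_c(\lambda),p_u(\lambda))$ onto $(0,1)$.
\end{corollary}

For site percolation on Fuchsian groups, Lalley~\cite{Lalley} showed that the corresponding dimension is continuous and strictly increasing. For branching Brownian motion on $\Haa^2$ it has a singularity on reaching the value $1/2$~\cite{LS}. This is the value at which a decay $e^{-\Delta r}$ stops being square integrable. Corollary~\ref{cor:dim} shows that Voronoi percolation passes through it analytically.

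Analyticity away from criticality is known for many percolation functions; see Kesten~\cite{Kesten}, Georgakopoulos and Panagiotis~\cite{GP}, and Hermon and Hutchcroft~\cite{HH}. Those proofs exploit the rarity of large finite clusters and do not apply on the critical curve. Critical exponents on hyperbolic graphs were obtained by Hutchcroft~\cite{Hut}, and sharpness of the phase transition in our model by Li and Liu~\cite{LL}. From the literature on hyperbolic percolation, the proof of Theorem~\ref{thm:main} uses only that $0<p_c<1$.

\vspace{1ex}

{\bf Outline of the proof.}
Unbounded clusters exist if $\Delta<d-1$ and do not exist if $\Delta>d-1$. So Theorem~\ref{thm:main} follows from Theorem~\ref{thm:rate} and the implicit function theorem.

To continue $\tau(r)$ to complex parameters, we expand it in the effect of adding $k$ points to the Poisson process. An added point can affect a connection only if every slab separating it from the two endpoints is crossed twice. We show that, for a slab of width $\ell$, this has probability $O(e^{-\alpha\ell})$ with $\alpha>d-1$, which beats the growth of volume. In the planar non-uniqueness phase a single crossing is far too likely for this purpose, and we obtain the bound by following the interfaces between black and white. Lemma~\ref{lem:forest} then provides, for any $k$ points, enough \emph{disjoint} separating slabs to bound the $k$-th term of the expansion. The result is a holomorphic extension of $\tau(r)$ to a domain that does not depend on $r$.

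To pass from $\tau$ to $\Delta$ we must exclude zeros. We cut two independent connections at a common bottleneck and exchange their second halves. This shows that $\tau(r)\tau(r+2)-\tau(r+1)^2$ is exponentially smaller than either term. The two-constants theorem carries this cancellation to complex parameters, where it forces $\tau(n+1)/\tau(n)$ to converge.

Several ingredients have precedents. Lemma~\ref{lem:rate} adapts standard supermultiplicativity and branching arguments (compare~\cite{Lalley,BJST}), using the second moment method of Lyons~\cite{Lyons}. The bottlenecks play the role of the renewal points of Ornstein-Zernike theory on $\mathbb Z^d$~\cite{CCC,CI}. Disjoint occurrence inequalities were applied conditionally on a Voronoi tessellation in~\cite{Van}. Lemma~\ref{lem:forest} uses a net-tree as in~\cite{HPM}, and is related to the ``magic lemma'' of~\cite{BSrec}, which was brought to hyperbolic percolation in~\cite{Hut}.

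\section{Notation and preliminaries}\label{sec:prelim}

We write $h:=d-1$. The letters $c,C$ stand for positive constants that may change from line to line.

\subsection{Hyperbolic geometry and slabs}

In the half-space model, $\Haa^d$ consists of the points $x=(\xi,y)\in\eR^h\times(0,\infty)$, with
$$\cosh\dist(x,x')=1+\frac{|x-x'|^2}{2yy'},\qquad dx=y^{-d}\,d\xi\,dy.$$
We put $o:=(0,1)$. The open ball $B(x,r)$ has volume of order $e^{hr}$ for $r\geq1$. A \emph{net} of a set is a maximal $1$-separated subset of it.

Given a unit speed geodesic $\gamma$, called the \emph{axis}, let $\gamma(\pi(x))$ be its nearest point to $x$ and let $\rho(x):=\dist(x,\gamma)$. The function $\pi$ is $1$-Lipschitz, and its level sets $H_t:=\{\pi=t\}$ are totally geodesic hyperplanes. We call $S[s,t]:=\{s\leq\pi\leq t\}$ a \emph{slab} of \emph{width} $t-s$, with left \emph{face} $H_s$ and right face $H_t$. Slabs of equal width are isometric, and the points equidistant from the two faces form $H_{(s+t)/2}$. In the half-space model, $\{R_1\leq|x-(\xi,0)|\leq R_2\}$ is a slab of width $\log(R_2/R_1)$.

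The distance formula in Fermi coordinates gives
$$\cosh\dist(x,x')\geq\cosh\rho(x)\cosh\rho(x')\big(\cosh(\pi(x)-\pi(x'))-1\big).$$
Hence
\begin{equation}\label{eq:fermi}
\dist(x,x')\geq\rho(x)+\rho(x')+|\pi(x)-\pi(x')|-C\qquad\text{if }|\pi(x)-\pi(x')|\geq1.
\end{equation}
A net of $H_t$ has $O(e^{(h-1)k})$ points with $k\leq\rho<k+1$.

\subsection{Coloured Poisson processes}

A \emph{configuration} $Z=\Zb\cup\Zw$ is a locally finite set of black and white \emph{nuclei}. The Voronoi cell of a nucleus consists of the points that have no strictly nearer nucleus, and is closed and convex. A point $u$ is \emph{black} if $\dist(u,\Zb)\leq\dist(u,\Zw)$, and \emph{white} if $\dist(u,\Zw)\leq\dist(u,\Zb)$. We write $x\lra x'$ if a continuous path of black points joins $x$ to $x'$. Events defined by the existence of paths are projections of Borel sets, so they are measurable once the probability space is completed.

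We use the parameter $z=(\beta,\omega):=(p\lambda,(1-p)\lambda)$. Under $\Pee_z$, the sets $\Zb$ and $\Zw$ are independent Poisson processes of intensities $\beta$ and $\omega$. We write $z\leq z'$ if $\beta\leq\beta'$ and $\omega\geq\omega'$. An event is \emph{increasing} if it is preserved by adding black nuclei and deleting white ones. Its probability is then non-decreasing in $z$.

For a coloured point $x$, put $\nabla_xf(Z):=f(Z\cup\{x\})-f(Z)$. We need the following facts, in which $Z$ is a Poisson process of coloured points with $\sigma$-finite intensity measure $\mu$, and $f$ is bounded and measurable.
\begin{itemize}
\item \emph{Harris' inequality}~\cite[Chapter 20]{LP}. Increasing events are positively correlated.
\item \emph{Poincar\'e's inequality}~\cite[Chapter 18]{LP}. $\Var f\leq\int\Ee(\nabla_xf)^2\,\mu(dx)$.
\item \emph{The perturbation formula}~\cite[Chapter 19]{LP}. If $\nu$ is a finite signed measure with $\mu+\nu\geq0$, then
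\begin{equation}\label{eq:taylor}
\Ee_{\mu+\nu}f=\Ee_\mu f+\sum_{k\geq1}\frac1{k!}\int\Ee_\mu\nabla_{x_1}\cdots\nabla_{x_k}f\;\nu(dx_1)\cdots\nu(dx_k).
\end{equation}
\end{itemize}
Let $\Pee^\circ$ denote probability conditional on the positions of the nuclei. Under $\Pee^\circ$ the colours are independent. So we may use the \emph{van den Berg-Kesten-Reimer inequality}~\cite{Reimer}: the probability that two events are witnessed by the colours of two disjoint finite sets of nuclei is at most the product of their probabilities.

A ball is \emph{empty} if it contains no nucleus. Suppose that an empty ball of radius at least $t\geq2$ comes within distance $1$ of $a$. Then there is an empty ball of radius $t-1$ around one of the $O(e^{ht})$ points of a net of $B(a,t+2)$. Therefore, locally uniformly in $z$,
\begin{equation}\label{eq:empty}
\Pee_z(\text{an empty ball of radius $\geq t$ comes within distance $1$ of $a$})\leq C\exp(-ce^{ht}).
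\end{equation}

A path is \emph{certified} in an open set $O$ if, for each of its points $u$, there is $v\in\Zb$ such that $B(u,\dist(u,v))$ contains no white nucleus and has its closure in $O$. The existence of such a path between two given points is an increasing event that depends only on $Z\cap O$. Certified paths are black, and every compact black path is certified in a large enough ball.

\subsection{A fact from complex analysis}

\begin{lemma}\label{lem:twoconst}
For every $\eps>0$ there is $\delta>0$ with the following property. If $g$ is holomorphic on the unit bidisc, $|g|\leq M$ everywhere and $|g|\leq m\leq M$ on $[0,1)^2$, then $|g|\leq m^{1-\eps}M^\eps$ on the bidisc of radius $\delta$.
\end{lemma}

\begin{proof}
Apply the two-constants theorem~\cite[Section 4.3]{Ransford} in each variable in turn, on the unit disc slit along $[0,1)$. The harmonic measure of the slit tends to one at its tip.
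\end{proof}

\section{Proofs}

\subsection{The decay rate detects unbounded clusters}

\begin{lemma}\label{lem:rate}
The limit $\Delta(z)\in[0,\infty)$ exists. It is non-increasing and upper semicontinuous in $z$, and has the following properties.
\begin{itemize}
\item[{\bf(i)}] $\tau_z(r)\leq e^{-\Delta r}$, and $\Pee_z(B(x,1)\lra B(x',1))\leq Ce^{-\Delta\dist(x,x')}$.
\item[{\bf(ii)}] If $\Delta>h$, then almost surely all clusters are bounded.
\item[{\bf(iii)}] If $0<\sigma<h-\Delta$, then with positive probability some cluster accumulates on a subset of the ideal boundary of Hausdorff dimension at least $\sigma$.
\item[{\bf(iv)}] If $d=2$ and $\Delta(\beta,\omega)<1$, then $\Delta(\omega,\beta)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Harris' inequality gives $\tau(r+s)\geq\tau(r)\tau(s)$. The event that a given ball is entirely black is increasing and has positive probability, so $\tau$ is bounded below on bounded intervals. By Fekete's lemma the limit exists and equals $\inf_{r>0}(-\frac1r\log\tau(r))$. This gives the first bound in (i). The second follows from Harris' inequality on asking both balls to be black.

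Probabilities of connections certified in a ball are continuous in $z$. Their supremum $\tau_z(r)$ is thus lower semicontinuous, and $\Delta$ is upper semicontinuous. For (ii), cover a sphere of radius $r$ by $O(e^{hr})$ unit balls and use (i).

For (iii), take an integer $b\geq4$ and put $\Acal:=\{0,\dots,\lfloor b/2\rfloor\}^h$. The points $(\sum_{t=1}^na_tb^{-t},b^{-n})$ with all $a_t\in\Acal$ form generation $n$ of a tree rooted at $o$. Its edges have length $\log b+O(1)$. So for large $b$ the endpoints of each edge are connected with probability greater than $\kappa:=2b^\sigma(b/2)^{-h}$. Call an edge \emph{open} if its endpoints are joined by a path certified in the ball of radius $s$ around the parent. There are finitely many edges up to isometry, so we can fix $s$ such that each edge is open with probability at least $\kappa$.

Let $O_v$ be the event that all edges between $o$ and $v$ are open. Let $u,v$ be in generation $n$, with last common ancestor in generation $t$. Descendants of different children of that ancestor are horizontally at least $b^{-t-1}/3$ apart. Hence there is a constant $K$ such that the ancestors of $v$ in generations $\geq t+K$ are at distance more than $2s$ from all ancestors of $u$. The event $E$ that the edges leading to $v$ are open from generation $t+K$ onwards is then independent of $O_u$. Harris' inequality gives $\Pee(O_v)\geq\kappa^{t+K}\Pee(E)$, so
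$$\Pee(O_u\cap O_v)\leq\kappa^{-t-K}\,\Pee(O_u)\Pee(O_v).$$

Let $m$ be the law of $\sum_{t\geq1}a_tb^{-t}$ for independent uniform digits $a_t\in\Acal$. Let $m_n$ have density $1_{O_v}/\Pee(O_v)$ with respect to $m$ on the points whose first $n$ digits are those of $v$. Its expected mass is one, and
$$\Ee\iint|\xi-\xi'|^{-\sigma}\,dm_n\,dm_n\leq C\sum_{t\geq0}\Big(\frac{b^\sigma}{\kappa|\Acal|}\Big)^t\leq C.$$
This also bounds the second moment of the mass. By the Paley-Zygmund and Markov inequalities, with positive probability infinitely many $m_n$ have mass at least $1/2$ and energy at most a fixed constant. A weak limit of these is a non-zero measure of finite $\sigma$-energy, carried by the endpoints of open rays from $o$. Frostman's criterion gives (iii).

For (iv), note that all certifying balls above lie in a set that is bounded in the Euclidean sense. Place small dilated copies of the tree near $(-1,0)$ and $(1,0)$, and join their roots by a certified path. By Harris' inequality there is $M$ such that, with positive probability, a black curve certified in $\{1/M<|x|<M\}$ runs from the negative to the positive real axis. This curve separates the faces of the slab $\{1/M\leq|x|\leq M\}$. Such events are independent for disjoint slabs.

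Almost surely at most three cells meet at any point. So a white path between two given points can be rerouted to contain no black point, and then cannot meet such a curve. White connection probabilities therefore decay exponentially.
\end{proof}

\subsection{Crossing slabs}

A \emph{box} is a set $\Kcal=\{z:z^-\leq z\leq z^+\}\subseteq(0,\infty)^2$ with non-empty interior. It is \emph{admissible} if $\Delta^+:=\Delta(z^+)>h-1$. From here to the end of Section~\ref{sec:gates} we fix an admissible box. All constants are uniform in $z\in\Kcal$ and in the slab under consideration.

Call points $a,a'$ \emph{linked} if there are $u,u'$, with $u=u'$ or $u\lra u'$, such that $B(u,\dist(u,a))$ and $B(u',\dist(u',a'))$ are empty.

\begin{lemma}\label{lem:link}
For every $\eps>0$ there are $c,C$ such that the following holds for every slab of width $\ell\geq1$ and every $w\geq0$. The probability that there are linked points $a,a'$ on opposite faces with $\rho(a)+\rho(a')\geq w$ is at most $Ce^{-(\Delta^+-\eps)\ell-cw}$.
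\end{lemma}

\begin{proof}
We may assume that $\Delta^+-\eps>h-1$. Fix points $a_0,a_0'$ at large distance $R$, and suppose that linked points $a,a'$ lie within distance $1$ of them. Let $\delta>0$ be small. By~\eqref{eq:empty}, outside an event of probability $Ce^{-\Delta^+R}$ both empty balls have radius less than $\delta R$. In that case $B(a_0,\delta R+1)\lra B(a_0',\delta R+1)$. By Lemma~\ref{lem:rate}(i) this has probability at most $Ce^{2h\delta R-\Delta^+(1-2\delta)R}$. For small $\delta$ the total is at most $Ce^{-(\Delta^+-\eps)R}$. Now sum over $a_0,a_0'$ in nets of the two faces, using~\eqref{eq:fermi}.
\end{proof}

We need events that depend only on the nuclei inside a slab $S$. The \emph{wired tessellation} of $S$ is the Voronoi tessellation of $S$ whose sites are the nuclei in $S$ and the two faces. We call the cells of the faces \emph{collars}, and the other cells \emph{wired cells}. A bounded set meets finitely many of them. Two observations follow from the definition.
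\begin{itemize}
\item If $u$ lies in a collar and $a$ is its nearest point on the corresponding face, then $B(u,\dist(u,a))$ is empty and the segment $ua$ lies in the collar.
\item Whatever the configuration outside $S$, each wired cell is contained in the Voronoi cell of its nucleus. In $S$ minus the collars the two tessellations coincide.
\end{itemize}

A \emph{crossing} of $S$ is a path between the faces that stays in the union of the collars and the black wired cells. This union consists of the $u\in S$ with
$$\dist(u,(\Zb\cap S)\cup\partial S)\leq\dist(u,\Zw\cap S).$$
So a black path between the faces contains a crossing, and a crossing of $S$ contains a crossing of each sub-slab. Let $\cross(S)$ be the event that there is a crossing.

Two nuclei in $S$ are \emph{adjacent} if their wired cells meet. A \emph{bridge} is a path in this graph whose first cell meets the left collar and whose last cell meets the right collar. A crossing exists exactly when the collars meet or there is a black bridge. In both cases the faces contain linked points. Hence, if $S$ has width $\ell$,
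\begin{equation}\label{eq:cross}
\Pee_z(\cross(S))\leq C_\eps e^{-(\Delta^+-\eps)\ell}.
\end{equation}
A point $u$ in both collars lies on the middle hyperplane and is the centre of an empty ball of radius at least $\rho(u)+\ell/2-C$. Summing~\eqref{eq:empty} over a net of that hyperplane gives
\begin{equation}\label{eq:collars}
\Pee_z(\text{the collars of $S$ meet})\leq C\exp(-ce^{h\ell/2}).
\end{equation}

Let $\two(S)$ be the event that the collars meet, or that there are black bridges in two different components of the graph on the black nuclei in $S$. It depends only on $Z\cap S$. When it fails, the slab screens one side from the other.

\begin{lemma}\label{lem:screen}
Let $S=S[s,t]$ and $x,x'\in\{\pi\leq s\}$. Let $Z,\tilde Z$ be configurations that agree on $\{\pi\leq t\}$ and for which $\two(S)$ fails. Then $x\lra x'$ in $Z$ if and only if $x\lra x'$ in $\tilde Z$.
\end{lemma}

\begin{proof}
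Let $u$ be a point with $\pi(u)<t$ that is not in the right collar. We claim that $B(u,\dist(u,H_t))$ contains a nucleus. Otherwise the corresponding ball is empty for every point on the shortest segment from $u$ to $H_t$. If $\pi(u)\geq(s+t)/2$, this puts $u$ in the right collar. If not, the segment meets the middle hyperplane in a point of both collars. Both are impossible, so the claim holds. Thus $u$ has the same nearest nuclei in $Z$ and $\tilde Z$.

Take a black path from $x$ to $x'$ in $Z$. If it avoids the right collar, it is black in $\tilde Z$. Otherwise its part before the first visit to the right collar is black in $\tilde Z$, and the portion of that part after the last visit to the left collar yields a black bridge. So $x$ is connected in $\tilde Z$ to a black bridge. Reversing the path shows the same for $x'$. The two bridges lie in the same component, so $x\lra x'$ in $\tilde Z$. The converse follows by symmetry.
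\end{proof}

The next lemma says that, for all but extremely unlikely positions of the nuclei, the colours alone make a crossing exponentially expensive.

\begin{lemma}\label{lem:quenched}
For every $M>0$ there are $c,C$ such that, for every slab $S$ of width $\ell$,
$$\Pee_z\big(\Pee^\circ(\cross(S))>e^{-c\ell}\big)\leq Ce^{-M\ell}.$$
\end{lemma}

\begin{proof}
By~\eqref{eq:collars} we can fix $L$ such that the collars of a slab $T$ of width $L$ meet with probability at most $\eps:=e^{-2ML}/20$. By Lemma~\ref{lem:link} and~\eqref{eq:empty}, there is a ball $B$ such that, with probability at least $1-\eps$, every black bridge of $T$ has its first nucleus in $B$. Let $E$ be the event that $T$ has no crossing after all nuclei in $B$ are recoloured white. Then $\Pee_z(E)\geq1-2\eps$, so $\Pee^\circ(E)\geq1/2$ with probability at least $1-4\eps$.

Fix $N$ such that $|Z\cap B|\leq N$ with probability at least $1-\eps$. Since $E$ does not depend on the colours in $B$, with probability at least $1-5\eps$ we have
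$$\Pee^\circ(\cross(T)^c)\geq\delta:=\tfrac12\min_{\Kcal}(1-p)^N.$$

Now place $m=\lfloor\ell/L\rfloor$ consecutive slabs of width $L$ in $S$. This bound holds for at least half of them, except with probability $2^m(5\eps)^{m/2}=e^{-MLm}$. When it does, $\Pee^\circ(\cross(S))\leq(1-\delta)^{m/2}$.
\end{proof}

\subsection{Double crossings cost more than volume grows}

\begin{proposition}\label{prop:two}
Suppose that
\begin{itemize}
\item[{\bf(i)}] $\Delta^+\geq h$, or
\item[{\bf(ii)}] $d=2$ and the box obtained from $\Kcal$ by exchanging the colours is also admissible.
\end{itemize}
Then there are $\alpha>h$ and $C_0\geq1$ such that, for all $z\in\Kcal$ and all slabs $S$ of width $\ell$,
\begin{equation}\label{eq:two}
\Pee_z(\two(S))\leq C_0e^{-\alpha\ell}.
\end{equation}
\end{proposition}

\begin{proof}
(i) Two vertex-disjoint black bridges exist with conditional probability at most $\Pee^\circ(\cross(S))^2$. By Lemma~\ref{lem:quenched} and~\eqref{eq:collars},
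$$\Pee_z(\two(S))\leq e^{-c\ell}\,\Pee_z(\cross(S))+Ce^{-(h+1)\ell}.$$
Now use~\eqref{eq:cross} with $\eps=c/2$.

\vspace{1ex}

(ii) Almost surely at most three cells meet at a point, both in the Voronoi tessellation and in the wired tessellation of a given slab. The points that are both black and white form disjoint simple curves, closed or bi-infinite, which we call \emph{interfaces}.

If the collars of $S$ are disjoint, a \emph{seam} of $S$ is an arc of an interface that has one end in each collar and otherwise lies in $S$ minus the collars. Seams are determined by $Z\cap S$. The cells along one side of a seam form a black bridge, and those along the other side form a white bridge. For $i=1,2$, let $s_i(\ell)$ be the supremum over $z\in\Kcal$ of the probability that a slab of width $\ell$ has disjoint collars and at least $i$ seams. Put
$$\iota_i:=\liminf_{\ell\to\infty}\big(-\tfrac1\ell\log s_i(\ell)\big)\in[0,\infty].$$

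Suppose that the collars are disjoint and two black components contain bridges. On the side facing the other component, the boundary of each component runs from the left collar to the right collar. It therefore contains an arc joining the collars and otherwise avoiding them. The cells across this arc are white, so it is a seam. The two components give different seams. In view of~\eqref{eq:collars}, it thus suffices to prove that $\iota_2>1$.

\emph{A second seam has an exponential cost.} Two seams, extended through the collars to the faces, cut $S$ into a lower, a middle and an upper region. The interior of each wired cell lies in one of these regions. The lower seam is witnessed by the colours of cells in the lower and middle regions. The cells just above the upper seam form a monochromatic bridge in the upper region. Reimer's inequality and Lemma~\ref{lem:quenched}, applied to both colours, give $s_2(\ell)\leq2e^{-c\ell}s_1(\ell)+Ce^{-2\ell}$. Hence
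\begin{equation}\label{eq:iota}
\iota_2\geq\min(\iota_1+c,2),
\end{equation}
and it remains to prove that $\iota_1\geq1$.

\emph{An interface escapes or returns.} Fix $0<\delta<\theta<1$, and put $S=S[0,\ell]$, $S'=S[0,\theta\ell]$ and $S''=S[\theta\ell,\ell]$. Orient the seams of $S$ from left to right. By Lemma~\ref{lem:link}, \eqref{eq:empty} and~\eqref{eq:collars}, there is $M$ such that the following hold with probability at least $1-Ce^{-\ell}$:
\begin{itemize}
\item the collars of $S'$ are disjoint, and so are those of $S''$;
\item every seam of $S$ starts within distance $\delta\ell$ of a point of $H_0$ with $\rho\leq M\ell$.
\end{itemize}
Assume this. The left collar of $S$ cannot reach the middle hyperplane of $S'$, since it would do so at a point of both collars of $S'$. So it equals the left collar of $S'$. Likewise $S$ and $S''$ have the same right collar. A seam of $S$ therefore contains a seam of $S'$ and a seam of $S''$.

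Follow the interface beyond the end of a seam of $S$. If it returns to $\{\pi\leq\theta\ell\}$, then it traverses a second seam of $S''$, from right to left. By independence, this case has probability at most $s_1(\theta\ell)\,s_2((1-\theta)\ell)$.

Otherwise the interface has an infinite tail inside the half-plane $F:=\{\pi>\theta\ell\}$. It also meets $B(a,\delta\ell+1)$ for one of $O(\ell)$ points $a$ in a net of $H_0$. Fix such an $a$. Since $\dist(a,F)\geq\theta\ell$, the half-plane $F$ subtends an angle $O(e^{-\theta\ell})$ at $a$. So it has at least $ce^{\theta\ell}$ disjoint images under rotations about $a$. An interface has tails in at most two of these images.

The expected number of interfaces meeting $B(a,\delta\ell+1)$ is $O(e^{\delta\ell})$, because the number of cells meeting a unit ball has bounded second moment by~\eqref{eq:empty}. By rotational invariance, one of these interfaces has a tail in $F$ with probability $O(e^{(\delta-\theta)\ell})$. Altogether, for $\ell\geq1$,
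$$s_1(\ell)\leq C\ell e^{(\delta-\theta)\ell}+s_1(\theta\ell)\,s_2((1-\theta)\ell).$$
Letting $\ell\to\infty$ and then $\delta\to0$ gives $\iota_1\geq\min(\theta,\theta\iota_1+(1-\theta)\iota_2)$. If $\iota_1<1$, choose $\theta\in(\iota_1,1)$. By~\eqref{eq:iota} both terms of the minimum exceed $\iota_1$, a contradiction.
\end{proof}

\subsection{Separating many points by disjoint slabs}

The following lemma is deterministic. It says that the volume available to $k$ points grows by at most a factor $O(b^h)$ for each separating slab of width about $\log b$.

\begin{lemma}\label{lem:forest}
Let $b\geq100$. To each $\mathbf x=(x_1,\dots,x_k)\in(\Haa^d)^k$ one can measurably assign a family $\Scal(\mathbf x)$ of pairwise disjoint slabs of width $\log(b/16)$ such that the following hold. Each slab in the family contains none of $o,x_1,\dots,x_k$ and separates $o$ from some $x_i$. Moreover, for some $C=C(b,d)$ and all $k\geq1$,
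$$\int(2b^h)^{-|\Scal(\mathbf x)|}\,d\mathbf x\leq C^kk!.$$
\end{lemma}

\begin{proof}
Put $x_0:=o$, write $x_i=(\xi_i,y_i)$, and let $j_i:=\lceil\log_by_i\rceil$. In particular $j_0=0$. All choices below are made by order of index.

\emph{A tree.} Let $N_j$ be empty for $j<\min_ij_i$. For larger $j$, let $N_j$ be a maximal subset of $N_{j-1}\cup\{i:j_i=j\}$ whose points $\xi_i$ are pairwise more than $b^j$ apart. Let $J$ be the least $j\geq\max_ij_i$ with $|N_j|=1$. Call the element of $N_J$ the \emph{root}, and set $m_i:=J$ if $i$ is the root.

For any other $i$, let $m_i$ be the least $j\geq j_i$ with $i\notin N_j$. Choose a \emph{parent} $P(i)\in N_{m_i}$ with $|\xi_i-\xi_{P(i)}|\leq b^{m_i}$. Then $j_{P(i)}\leq m_i\leq m_{P(i)}$, and the second inequality is strict unless $P(i)$ is the root. So $P$ defines a tree. Following parents and summing a geometric series, we see that
\begin{equation}\label{eq:cover}
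\text{if $j_l\leq j$, then $|\xi_l-\xi_i|\leq2b^j$ for some $i\in N_j$.}
\end{equation}

\emph{The slabs.} There are $\Lambda:=\sum_i(m_i-j_i)$ pairs $(i,j)$ with $j_i\leq j<m_i$, and each has $i\in N_j$. Call such a pair \emph{good} if $|\xi_l-\xi_i|>b^{j+1}$ for every $l\neq i$ with $l\in N_j$ or $j_l=j+1$.

Two elements of $N_j$ within distance $b^{j+1}$ cannot both belong to $N_{j+1}$. So if $(i,j)$ is not good, there is an $l$, possibly equal to $i$, with $|\xi_l-\xi_i|\leq b^{j+1}$ and $j+1\in\{j_l,m_l\}$. As $N_j$ is $b^j$-separated, each $l$ accounts for at most $2(2b+1)^h$ pairs. Thus at least $\Lambda-Ck$ pairs are good.

Let $\Scal(\mathbf x)$ consist of the slabs
$$S(i,j):=\{x:4b^j\leq|x-(\xi_i,0)|\leq b^{j+1}/4\},\qquad(i,j)\text{ good}.$$
If $j_l\leq j$, then by~\eqref{eq:cover} the distance $|\xi_l-\xi_i|$ is either at most $2b^j$ or greater than $b^{j+1}-2b^j$. Accordingly, $x_l$ lies strictly on the inner or the outer side of $S(i,j)$. If $j_l=j+1$, then $x_l$ lies on the outer side by goodness. If $j_l\geq j+2$, it does so because $y_l>b^{j+1}$.

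The point $x_i$ is on the inner side. Since $j<J$, either $|N_j|\geq2$ or some $j_l$ exceeds $j$, so some point is on the outer side. Hence $S(i,j)$ separates $o$ from one of $x_1,\dots,x_k$.

Slabs with the same $j$ are disjoint by goodness. If $j'<j$, then $S(i',j')$ lies within Euclidean distance $b^j/4$ of $(\xi_{i'},0)$. The dichotomy above, applied to $l=i'$, shows that it misses $S(i,j)$.

\emph{The integral.} Fix the data $(P,(j_i),(m_i))$. The differences $\xi_i-\xi_{P(i)}$ are obtained from $(\xi_1,\dots,\xi_k)$ by a linear map of determinant $\pm1$. Also $\int_{b^{j-1}}^\infty y^{-d}dy\leq b^{h(1-j)}$. So the set of $\mathbf x$ producing these data has volume at most
$$\prod_{i\neq\text{root}}(2b^{m_i})^h\prod_{i=1}^kb^{h(1-j_i)}=(2b)^{hk}\,b^{h(\Lambda-J)}\leq(2b)^{hk}\,b^{h\Lambda}.$$

To count the data, define the \emph{word} of $i$ recursively. For $t=m_i,m_i-1,\dots,j_i$, list in brackets the words of the children $l$ of $i$ with $m_l=t$, and put an arrow between consecutive values of $t$. The word of the root has $\Lambda$ arrows and $2k$ brackets. Together with the order in which the indices are visited, it determines $P$ and all differences between the numbers $j_i$ and $m_i$. Since $j_0=0$, it determines the data.

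There are thus at most $(k+1)!\,4^k\binom{\Lambda+2k}{2k}$ choices of data for each $\Lambda$. Using $|\Scal(\mathbf x)|\geq\Lambda-Ck$, the integral is at most
$$C^k(k+1)!\sum_{\Lambda\geq0}\binom{\Lambda+2k}{2k}2^{-\Lambda}=C^k(k+1)!\,2^{2k+1}.$$
This is at most $C^kk!$ for a larger $C$.
\end{proof}

\subsection{Extending the connection probability to complex parameters}

Let $o'$ be a point at distance $r$ from $o$, and let $f$ be the indicator of $\{o\lra o'\}$. We write $\nabla^{\mathrm b}_x$ and $\nabla^{\mathrm w}_x$ for the effect of adding a black, respectively white, nucleus at $x$.

\begin{proposition}\label{prop:ext}
Suppose that~\eqref{eq:two} holds with $\alpha>h$. Then there are a complex bidisc centred at $z^+$ and a constant $C$, neither depending on $r$, such that $z\mapsto\tau_z(r)$ extends holomorphically to this bidisc with $|\tau_z(r)|\leq Ce^{\alpha r}$. At $z=z^+$,
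\begin{equation}\label{eq:russo}
\partial_\beta\tau_z(r)=\int\Ee_z\nabla^{\mathrm b}_xf\,dx,\qquad\partial_\omega\tau_z(r)=\int\Ee_z\nabla^{\mathrm w}_xf\,dx.
\end{equation}
\end{proposition}

\begin{proof}
Since $\alpha>h$, we can fix $b\geq100$ with $C_0(b/16)^{-\alpha}\leq(2b^h)^{-1}$. Let $x_1,\dots,x_k$ be coloured points and let $S\in\Scal(\mathbf x)$. Write $S=S[s,t]$, with the axis oriented so that $\pi(o)<s$. We trim $S$ so that $o'$ also lies on its left, by putting
$$S^*:=S[\max(s,\pi(o')),t],$$
and we discard $S$ if $\pi(o')\geq t$. The width lost is at most the length of the part of the segment $oo'$ inside $S$. As the slabs are disjoint, the total width lost is at most $r$.

Some $x_i$ lies to the right of $S^*$, and none of $x_1,\dots,x_k$ lies in $S^*$. Suppose that $\two(S^*)$ fails for $Z$. By Lemma~\ref{lem:screen}, adding $x_i$ does not change $f$, whichever of the other points have been added. Hence $\nabla_{x_1}\cdots\nabla_{x_k}f=0$.

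The events $\two(S^*)$ for different slabs are independent. So for all $z_1\in\Kcal$,
$$\Ee_{z_1}|\nabla_{x_1}\cdots\nabla_{x_k}f|\leq2^ke^{\alpha r}\big(C_0(b/16)^{-\alpha}\big)^{|\Scal(\mathbf x)|}\leq2^ke^{\alpha r}(2b^h)^{-|\Scal(\mathbf x)|}.$$
By Lemma~\ref{lem:forest}, the integral of the left side over $\mathbf x$, summed over the colours, is at most $e^{\alpha r}C_1^kk!$. Here $C_1$ does not depend on $z_1$ or $r$.

Consider the series~\eqref{eq:taylor} in which $\mu$ is the intensity measure for $z_1$, and $\nu$ is the volume measure multiplied by $\beta-\beta_1$ on black points and by $\omega-\omega_1$ on white points. Although $\nu$ is infinite, our estimate shows that the series defines a holomorphic function $F(z)$ on the bidisc of radius $1/(2C_1)$ around $z_1$, with $|F|\leq2e^{\alpha r}$. Let $F_R$ be the same series with $\nu$ restricted to $B(o,R)$. Then $F_R\to F$ by dominated convergence.

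Now let $z\geq z_1$ be a real point of this bidisc with positive coordinates. By~\eqref{eq:taylor}, $F_R(z)$ is the probability of $o\lra o'$ when the parameter is $z$ inside $B(o,R)$ and $z_1$ outside. By monotonicity this is at most $\tau_z(r)$. It is at least the $\Pee_z$-probability of a connection certified in $B(o,R)$, which tends to $\tau_z(r)$. Hence $F(z)=\tau_z(r)$.

Choose $z_1$ in the interior of $\Kcal$ and close enough to $z^+$. Then the identity $F=\tau(r)$ holds on a full real neighbourhood of $z^+$, which gives the extension. Choosing $z_1=z^+$ instead identifies the one-sided derivatives at $z^+$, which gives~\eqref{eq:russo}.
\end{proof}

\subsection{Exchanging connections at gates}\label{sec:gates}

We now construct bottlenecks at which a connection splits into a left part and a right part. Fix $w>0$ and $0<\eta<1/4$. A \emph{block} is a slab of width four. For the definition we take it to be $S[-2,2]$, with halves $S^-:=S[-2,0]$ and $S^+:=S[0,2]$, and we assume that no nucleus lies on $H_0$. Put
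$$D^\pm:=H_{\pm1}\cap\{\rho\leq w\},\qquad K:=D^-\cup\gamma([-1,1])\cup D^+.$$
Let $Q$ and $Q'$ be the closed neighbourhoods of $K$ of radii $\eta$ and $4\eta$. Both lie inside the block.
\begin{itemize}
\item The half $S^\pm$ is \emph{ready} if it contains no nucleus in $Q'\setminus Q$ and, for the configuration $Z\setminus Q$, every crossing of $S^\pm$ meets $D^\pm$.
\item The half $S^\pm$ is \emph{filled} if all nuclei in $S^\pm\cap Q$ are black and every point of $S^\pm\cap K$ is within distance $\eta$ of one of them.
\end{itemize}
The block is a \emph{gate} if both halves are ready and filled.

\begin{lemma}\label{lem:gate}
Let $S[-2,2]$ be a gate for two configurations $Z,\tilde Z$ that agree on $\{\pi<0\}$, and let $\pi(x)\leq-2$. If $x$ is connected in $Z$ to a point of $\{\pi\geq0\}$, then $x\lra\gamma(0)$ in $\tilde Z$.
\end{lemma}

\begin{proof}
In a gate, every point of $Q$ is within $2\eta$ of a nucleus in $Q$, and more than $3\eta$ from all other nuclei. So the cells of the nuclei in $Q$ cover the connected set $Q$. They are black and convex, hence all connected to $\gamma(0)$. This applies to both configurations.

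Let $Z^-:=Z\cap\{\pi<0\}$, and let $Y$ be the union of the cells in $Z$ of the nuclei in $Z^-\cap Q$. Put
$$U:=\{\pi\geq0\}\cup\{u:\dist(u,H_0)\leq\dist(u,Z^-)\}.$$
Then $D^-\subseteq Y$ and $D^-\cap U=\emptyset$. Points outside $U$ have the same nearest nuclei in $Z$ and $\tilde Z$.

Take a black path in $Z$ from $x$ to $\{\pi\geq0\}$, and let $u$ be its first point in the closed set $U$. Suppose that the path does not meet $Y$ strictly before $u$. Continue it from $u$ along the shortest segment to $H_0$, which stays in $U$. Each point before $u$ has a nearest nucleus that is black and lies outside $Q$. Each point from $u$ onwards is at least as close to $H_0$ as to $Z^-$. So the new path contains a crossing of $S^-$ for $Z\setminus Q$. This crossing avoids $D^-$, which contradicts readiness.

Thus the path reaches $Y$ before it meets $U$. Up to that point it is black in $\tilde Z$, and it ends in the cell in $\tilde Z$ of a nucleus in $Q$.
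\end{proof}

Define
$$g_z(r,s,t):=\tau_z(r)\,\tau_z(r+s+t)-\tau_z(r+s)\,\tau_z(r+t).$$

\begin{proposition}\label{prop:swap}
There are $c,C$ such that $|g_z(r,s,t)|\leq Ce^{-(2\Delta^++c)r}$ for all $z\in\Kcal$, $r\geq1$ and $s,t\in[0,1]$.
\end{proposition}

\begin{proof}
Let $\eps$ satisfy $4\sqrt\eps=e^{-4(2\Delta^++1)}$. We first choose $w$ and $\eta$ so that a half is ready with probability at least $1-\eps$.

Suppose that a crossing of $S^-$ for $Z$ avoids $D^-$. Its first point $a'$ on $H_{-1}$ has $\rho(a')>w$. Before $a'$ it does not meet the right collar, so it is black from its last visit to the left collar until $a'$. Hence $a'$ is linked to a point of $H_{-2}$. By Lemma~\ref{lem:link} we can choose $w$ so that this has probability at most $\eps/2$. Since $K$ is compact and has volume zero, we can then choose $\eta$ so that $Q'$ contains a nucleus with probability at most $\eps/2$.

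Let $Z^1,Z^2$ be independent with law $\Pee_z$, and consider the events
\begin{align*}
E&:=\{\gamma(-s)\lra\gamma(r+t)\text{ in }Z^1\}\cap\{\gamma(0)\lra\gamma(r)\text{ in }Z^2\},\\
E'&:=\{\gamma(-s)\lra\gamma(r)\text{ in }Z^1\}\cap\{\gamma(0)\lra\gamma(r+t)\text{ in }Z^2\}.
\end{align*}
Both are increasing and have probability at most $e^{-2\Delta^+r}$. Also $g_z(r,s,t)=\Pee(E)-\Pee(E')$. Place $m=\lfloor r/4\rfloor$ consecutive blocks in $S[0,r]$. Let $G$ be the event that one of them is a gate for both configurations.

Suppose that block $i$ is the first common gate. Exchange the parts of $Z^1$ and $Z^2$ to the right of its middle hyperplane. This operation is a measure-preserving involution. It also preserves the event that block $i$ is the first common gate, because the conditions defining a gate concern the two halves separately.

By Lemma~\ref{lem:gate} and its mirror image, points on opposite sides of a gate are connected exactly when both are connected to its centre. Moreover, given the gate, each of these two connections is determined by the configuration on its own side. The exchange therefore turns $E$ into $E'$ and conversely. Summing over $i$ gives $\Pee(E\cap G)=\Pee(E'\cap G)$.

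It remains to bound $\Pee(E\setminus G)$, the case of $E'$ being identical. Condition on both configurations outside the sets $Q$ of all the blocks. This determines which halves are ready. Except with probability $2^m(4\eps)^{m/2}=e^{-4(2\Delta^++1)m}$, at least $m/2$ blocks have both halves ready in both configurations.

Each such block is a common gate if its four halves are filled. These events are increasing, conditionally independent, and have probability at least some $q>0$. The event that none of them occurs is decreasing. Harris' inequality, applied conditionally, gives
$$\Pee(E\setminus G)\leq e^{-4(2\Delta^++1)m}+(1-q)^{m/2}\,\Pee(E).$$
The proposition follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proposition}\label{prop:analytic}
Let $\Kcal$ be an admissible box for which~\eqref{eq:two} holds with $\alpha>h$. Then, on a neighbourhood of $z^+$, the function $\Delta$ is real-analytic, $\partial_p\Delta<0$, and $\tau$ has the asymptotics stated in Theorem~\ref{thm:rate}.
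\end{proposition}

\begin{proof}
\emph{Analyticity.} By Proposition~\ref{prop:ext}, $g_z(r,s,t)$ is holomorphic and $O(e^{2\alpha r})$ on a bidisc around $z^+$. Proposition~\ref{prop:swap} bounds it on a real rectangle with corner $z^+$. By Lemma~\ref{lem:twoconst}, there are a smaller bidisc $V$ and a constant $c>0$, fixed from now on, such that
\begin{equation}\label{eq:g}
|g_z(r,s,t)|\leq Ce^{-(2\Delta^++3c)r}\qquad(z\in V,\ r\geq1,\ s,t\in[0,1]).
\end{equation}
Put $q_n(z):=\tau_z(n+1)/\tau_z(n)$. If $|\tau_z(j)|\geq e^{-(\Delta^++c)j}$ for $j=n$ and $j=n+1$, then
\begin{equation}\label{eq:q}
|q_{n+1}(z)-q_n(z)|=\frac{|g_z(n,1,1)|}{|\tau_z(n)\tau_z(n+1)|}\leq C'e^{-cn}.
\end{equation}
At $z=z^+$ this applies for all large $n$. So $q_n(z^+)$ converges, and its limit must be $e^{-\Delta^+}$.

Let $\kappa:=e^{-\Delta^+}(1-e^{-c})$. Choose $n_0$ so large that $\sum_{n\geq n_0}C'e^{-cn}<\kappa/2$ and, at $z=z^+$,
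$$|q_{n_0}(z)-e^{-\Delta^+}|<\kappa/2,\qquad|\tau_z(n_0)|>e^{-(\Delta^++c)n_0}.$$
Shrink $V$ so that these two inequalities hold throughout $V$. Note that $|q_n-e^{-\Delta^+}|<\kappa$ implies $|q_n|\geq e^{-\Delta^+-c}$. Induction using~\eqref{eq:q} now shows that, for all $n\geq n_0$ and $z\in V$,
$$|q_n(z)-e^{-\Delta^+}|<\kappa,\qquad|\tau_z(n)|\geq e^{-(\Delta^++c)n}.$$
Thus $q_n$ converges uniformly on $V$, with error $O(e^{-cn})$, to a holomorphic function $q$ with values in the right half-plane. The function $-\log q$ extends $\Delta$. Moreover,
\begin{equation}\label{eq:asym}
\tau_z(n)=A(z)e^{-\Delta(z)n}\big(1+O(e^{-cn})\big)\qquad(z\in V),
\end{equation}
where $A:=\tau(n_0)q^{-n_0}\prod_{n\geq n_0}(q_n/q)$ is holomorphic and has no zeros.

\emph{Non-integer distances.} Let $z\in V$ be real, and put $u_n(s):=\tau_z(n+s)/\tau_z(n)$ for $s\in[0,1]$. By~\eqref{eq:g} with $t=1$, the functions $u_n$ converge to a limit $u$ with error $O(e^{-cn})$. By~\eqref{eq:g} again, $u(s+t)=u(s)u(t)$ when $s+t\leq1$. Also $u(1)=e^{-\Delta(z)}$, and $u(s)\geq\tau_z(s)$ is bounded away from zero. So $\log u$ is additive and bounded below, whence $u(s)=e^{-\Delta(z)s}$. This extends~\eqref{eq:asym} to all large $r$.

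\emph{The derivative in $p$.} Let $z=z^+$. By~\eqref{eq:cross} we can fix $L$ such that a slab of width $L$ has no crossing with probability at least $1/2$. Let $T$ be one of $\lfloor n/L\rfloor$ consecutive such slabs between $o$ and $o'$, where $\dist(o,o')=n$. Whatever the configuration outside $T$, we have $f=0$ with conditional probability at least $1/2$. Hence
$$\Var(f\mid Z\setminus T)\geq\tfrac12\,\Ee(f\mid Z\setminus T).$$
Since $\nabla^{\mathrm b}_xf\in\{0,1\}$ and $\nabla^{\mathrm w}_xf\in\{-1,0\}$, Poincar\'e's inequality yields
$$\tfrac12\tau_z(n)\leq\int_T\big(\beta\,\Ee\nabla^{\mathrm b}_xf-\omega\,\Ee\nabla^{\mathrm w}_xf\big)\,dx.$$
Summing over $T$ and using~\eqref{eq:russo}, we get $(\beta\partial_\beta-\omega\partial_\omega)\log\tau_z(n)\geq\frac12\lfloor n/L\rfloor$. By Cauchy's estimates we may differentiate~\eqref{eq:asym}, so $(\beta\partial_\beta-\omega\partial_\omega)\Delta\leq-1/(2L)$. As $\partial_\beta\Delta\leq0\leq\partial_\omega\Delta$ and $\lambda\geq\beta,\omega$, it follows that
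$$\partial_p\Delta=\lambda(\partial_\beta-\partial_\omega)\Delta\leq-1/(2L).$$
By continuity, $\partial_p\Delta<0$ near $z^+$.
\end{proof}

\begin{proofof}{Theorems~\ref{thm:main} and~\ref{thm:rate}}
Recall that $0<p_c(\lambda)<1$~\cite{BDRS}. By Lemma~\ref{lem:rate}(iii), $\Delta(\lambda,p)\geq h$ for $p<p_c(\lambda)$. By upper semicontinuity this also holds at $p=p_c(\lambda)$. So any point with $p_0\leq p_c(\lambda_0)$ is the corner $z^+$ of an admissible box to which Proposition~\ref{prop:two}(i) applies. Proposition~\ref{prop:analytic} gives the conclusions of Theorem~\ref{thm:rate} near that point.

By Lemma~\ref{lem:rate}(ii), $\Delta(\lambda,p)\leq h$ for $p>p_c(\lambda)$. Since $\Delta$ is now known to be continuous at the critical point, $\Delta(\lambda,p_c(\lambda))=h$.

Fix $\lambda_0$. The implicit function theorem gives a real-analytic function $\varphi$ near $\lambda_0$ such that $\varphi(\lambda_0)=p_c(\lambda_0)$ and $\Delta(\lambda,\varphi(\lambda))=h$. As $\partial_p\Delta<0$ there and $\Delta$ is monotone in $p$, we have $\Delta>h$ for $p<\varphi(\lambda)$ and $\Delta<h$ for $p>\varphi(\lambda)$. By Lemma~\ref{lem:rate}(ii) and (iii), $\varphi=p_c$ near $\lambda_0$. This proves Theorem~\ref{thm:main}, and shows that $\Delta<h$ whenever $p>p_c(\lambda)$.

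Finally, let $d=2$. By the last remark and Lemma~\ref{lem:rate}(iv), $\Delta(\lambda,p)>0=h-1$ whenever $p<1-p_c(\lambda)$. The region $p_c(\lambda)<p<1-p_c(\lambda)$ is open and invariant under exchanging the colours. Each of its points is therefore the corner $z^+$ of a box to which Proposition~\ref{prop:two}(ii) applies. Proposition~\ref{prop:analytic} completes the proof of Theorem~\ref{thm:rate}.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor:finite}}
We have $p_u=1-p_c$, and $p_c$ has limits $0$ and $1/2$ at the two ends of $(0,\infty)$~\cite{BS,HM1}. So $p_c$ is a non-constant analytic function, and the zeros of $p_c'$ and of $p_c-p$ are isolated. For $0<p<1/2$, the zeros of $p_c-p$ lie in a compact subset of $(0,\infty)$.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor:dim}}
Events invariant under all isometries have probability zero or one. So Lemma~\ref{lem:rate}(iii) shows that the dimension is almost surely at least $1-\Delta$.

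For the upper bound, cover the ideal boundary by $O(e^n)$ arcs of visual diameter $O(e^{-n})$ as seen from $o$. Choose them so that each lies in the interior of the ideal boundary of a half-plane at distance $n$ from $o$. If a cluster meeting $B(o,1)$ accumulates in a given arc, then a corresponding slab of width $n-1$ is crossed. By~\eqref{eq:cross}, the expected number of arcs for which this happens is $O(e^{(1-\Delta+\eps)n})$. So the accumulation points of these clusters form a set of dimension at most $1-\Delta$. Countably many unit balls cover $\Haa^2$, and the formula follows.

By Theorem~\ref{thm:rate}, $1-\Delta$ is analytic, has positive derivative in $p$, and vanishes at $p_c$. At $p_u$ there is a unique unbounded cluster~\cite{BS}, so Harris' inequality gives $\inf_r\tau(r)>0$ and hence $\Delta=0$. By upper semicontinuity, $1-\Delta\to1$ as $p\uparrow p_u$.
\end{proofof}

\end{document}
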